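# Distilling mixture models: Proper density estimation without extra components

Claude

*Autonomous unpublished manuscript*

**Abstract.** Flexible estimators learn the density of a finite mixture quickly, but they return more components than the mixture has, or no mixture at all. Returning at most the true number $k$ of components, known as proper learning, has required time exponential in $k$ unless the parameters are restricted. We introduce *mixture distillation*, which fits an unrestricted teacher and then fits a $k$-component student to it by linear programming. We prove that mixtures from a one-parameter exponential family can be properly learned to total variation error $\varepsilon$ in polynomial time, from $\tilde O(k/\varepsilon^2)$ samples. For Gaussian mixtures with a common covariance, we obtain polynomial time in every fixed dimension. When that covariance is spherical, we obtain time $\mathrm{poly}(d)(k/\varepsilon)^{O(\log k)}$ in any dimension $d$, where the best earlier exponent was $O(k^2)$. No separation, range bound or minimum weight is assumed.

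## 1 Introduction

A finite mixture describes a population through a few subgroups, each with its own parameter. An analyst who believes that there are $k$ subgroups usually wants a fitted model with $k$ of them. Polynomially many samples suffice for this, but the search for the model is nonconvex.

Fast algorithms are known when the form of the output is relaxed. On the line, one can return a piecewise polynomial (Chan et al., 2014), or a Gaussian mixture with $\tilde O(k)$ components (Liu, Li and Moitra, 2022). For identity-covariance Gaussians in $\mathbb R^d$, Diakonikolas and Kane (2020) return a mixture with far more than $k$ components in time $\mathrm{poly}(d)(k/\varepsilon)^{O(\log^2k)}$. For suitably bounded means, polynomial-time density estimates are available, again with no guarantee of $k$ components (Diakonikolas and Kane, 2024; Do and Dao, 2026).

Proper learners are much slower. Li and Schmidt (2017) need time $(k\log(1/\varepsilon))^{O(k^4)}+\tilde O(k/\varepsilon^2)$ for univariate Gaussians, and Suresh et al. (2014) need $\mathrm{poly}(d)(k/\varepsilon)^{O(k^2)}$ for spherical ones. Moment methods give sharp proper estimators for bounded means, with guarantees aimed at fixed or slowly growing $k$ (Wu and Yang, 2020; He and Cheng, 2026). Whether $k$-mixtures of simple parametric families can be properly learned in time $\mathrm{poly}(k,1/\varepsilon)$ is a long-standing question (Diakonikolas, 2016; Li and Schmidt, 2017).

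Our starting point is an idea of Huang, Tang and Kenney (2025). To find interpretable treatment-effect subgroups, they fit a flexible *teacher* and then fit a small decision tree, the *student*, to the teacher's predictions. The teacher handles the noise, and the student only has to simplify a known function. We carry this division of labor over to mixtures, where the second stage turns out to be solvable in polynomial time.

We make three contributions. First, we answer the question above affirmatively for all totally nonnegative families satisfying a computability condition, with nearly optimal sample size. These include the one-parameter exponential families. Second, we show that in any dimension, *any* sufficiently accurate Gaussian location mixture can be distilled to $k$ components in polynomial time. Third, we construct such a teacher. This answers the question for Gaussians with a common covariance in every fixed dimension, and gives, to our knowledge, the first proper learner for spherical mixtures that is subexponential in $k$. We do not resolve the case in which each Gaussian has its own variance, which Liu, Li and Moitra (2022) conjecture to be hard.

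Section 2 fixes notation. Section 3 presents the students and their guarantees, Section 4 supplies the Gaussian teacher, and Section 5 discusses limitations. All proofs are in the Appendix.

## 2 Setup and Notation

Let $\{P_\theta\}$ be a family of component distributions, and write $P_\nu=\int P_\theta\,d\nu(\theta)$. We call $P_\nu$ a *$k$-mixture* if $\nu$ is a probability measure supported on at most $k$ points, its *atoms*. Total variation distance is denoted by $\mathrm{TV}$.

**Definition 2.1 (Proper learner).** A proper learner receives $k$, $\varepsilon\in(0,1/2)$ and i.i.d. samples from an unknown $k$-mixture $P$. With probability at least $0.9$, it returns a $k$-mixture $\hat P$ from the same family with $\mathrm{TV}(P,\hat P)\le\varepsilon$.

A matrix is *totally nonnegative* (TN) if all its minors are nonnegative, and *totally positive* (TP) if all are positive. TN matrices are closed under products. They also diminish variation: $Ax$ has no more sign changes than $x$, ignoring zeros (Karlin, 1968).

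We write $\varphi_\theta$ for the density of $N(\theta,I_d)$, and $f_\mu=\int\varphi_\theta\,d\mu(\theta)$ for a possibly signed measure $\mu$. The letters $g,g'$ denote independent standard Gaussian vectors. Unless stated otherwise, $c,C>0$ are absolute constants that may change between lines.

Running times omit polynomial factors in the bit length of the input. The algorithm of Section 3.2 is sensitive to rounding, so we treat its rounding explicitly. The Gaussian algorithms are described in exact arithmetic, and need their numerical steps only to an accuracy inverse polynomial in the running time.

## 3 Mixture distillation

### 3.1 Overview

Mixture distillation has two stages. The teacher estimates the distribution with no limit on its complexity. The student is then required to reproduce certain linear summaries of the teacher. These requirements define a polytope of nonnegative weights on a finite list of components.

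A typical vertex of such a polytope has as many nonzero weights as there are summaries. For a single parameter, we use many summaries and identify a special vertex. In higher dimensions, we let the teacher select only $k$ summaries.

### 3.2 Single parameter setting

Let $\Theta\subseteq\mathbb R$ be an interval. Let $P_\theta$ have distribution function $F_\theta$ and density $p_\theta$ with respect to a fixed measure on $\mathbb R$.

**Assumption 1 (Total nonnegativity).** For all $x_1<\dots<x_m$ and $\theta_1<\dots<\theta_m$, we have $\det[p_{\theta_j}(x_i)]\ge0$.

Every one-parameter exponential family, written in terms of its sufficient statistic, satisfies Assumption 1. Examples are the Poisson, binomial, geometric and exponential families, and Gaussians with known variance or known mean. Logistic and Laplace location families also qualify (Karlin, 1968).

**Assumption 2 (Computability).** The values $F_\theta(x)$ and $F_\theta(x-)$ can be computed to $b$ bits in time $\mathrm{poly}(b)$. Given $x$ and $\tau>0$, one can compute in time $\mathrm{poly}(1/\tau)$ a nonempty finite set of parameters cutting $\Theta$ into relatively closed intervals, on each of which both values vary by at most $\tau$.

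Under Assumption 1 these values are monotone in $\theta$, so the second requirement amounts to being able to run bisection.

The student rests on the following fact. We order vectors in $\mathbb R^N$ lexicographically, comparing the last coordinate first.

**Proposition 3.1 (Lexicographic solutions are sparse).** *Let $A$ be TP. Suppose some $w^\circ\ge0$ with at most $k$ nonzero entries satisfies $l<Aw^\circ<u$. Let $w^*$ be the lexicographically smallest point of $\{w\ge0:\ l\le Aw\le u\}$. Then the support of $w^*$ is covered by $k$ pairs of adjacent indices.*

Adjacent indices will represent nearly identical components, so each pair can be merged. For equality constraints, the sparsity of extremal solutions is classical (Karlin and Studden, 1966). Proposition 3.1 says that an extremal solution also competes with the sparsest point anywhere inside a band, however ill-conditioned $A$ is.

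The algorithm uses $n$ samples, with $n$ a multiple of $k$, and a tolerance $\tau=C\sqrt{\log n/(kn)}$. To break ties, append an independent uniform variable to each observation and order the pairs by observation first.

1. **Teacher.** Cut the sample space at the first $n-1$ order statistics, giving $n$ *cells*. Group them into $k$ *blocks* of $n/k$ consecutive cells. A *window* is an initial run of cells of one block. Let $b\in\mathbb R^n$ list the empirical probabilities of the windows.
2. **Components.** Apply Assumption 2 at every observation to obtain $\theta_1<\dots<\theta_N$. Let $A_{ij}$ be the probability of window $i$ under $P_{\theta_j}$. Compute a rational TP matrix $\tilde A$ within $\tau$ of $A$ entrywise.
3. **Student.** Find the lexicographically smallest $w\ge0$ with $\|\tilde Aw-b\|_\infty\le5\tau$. Merge its $k$ adjacent pairs and normalize.

**Theorem 3.1 (Proper learning with a single parameter).** *Under Assumptions 1 and 2, this algorithm is a proper learner with $n=O(k\varepsilon^{-2}\log(k/\varepsilon))$ samples and running time $\mathrm{poly}(k,1/\varepsilon)$.*

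The sample size is optimal up to the logarithm, since Gaussian location mixtures require $\Omega(k/\varepsilon^2)$ samples (Suresh et al., 2014).

### 3.3 General setting with multivariate Gaussian components

Now let $P_\theta=N(\theta,I_d)$. The parameters have no useful ordering, so Proposition 3.1 does not apply. We ask instead that the teacher be a mixture $f_{\hat\nu}$, where $\hat\nu=\sum_{i=1}^N\hat w_i\delta_{\theta_i}$ and $N$ is arbitrary. Like Huang, Tang and Kenney (2025), we place no restriction on how the teacher was fitted.

**Assumption 3 (Accurate teacher).** For some probability measure $\nu$ with at most $k$ atoms, $\mathrm{TV}(f_{\hat\nu},f_\nu)\le(\varepsilon/(kd))^{C_0}$, where $C_0$ is a sufficiently large absolute constant.

Define the positive definite kernel
$$K(\theta,\theta')=20\int_{1/20}^{1/10}e^{-s|\theta-\theta'|^2}\,ds,$$
with feature map $\Phi$, and put $\|\mu\|_K=\|\int\Phi\,d\mu\|$. The student is computed from the teacher's $N\times N$ kernel matrix.

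1. Let $\Pi_V$ be the projection onto the top $k$-dimensional eigenspace $V$ of $\sum_i\hat w_i\,\Phi(\theta_i)\otimes\Phi(\theta_i)$. Set $\rho_i=\mathrm{dist}(\Phi(\theta_i),V)$.
2. Find a basic optimal solution of
$$\min_{w\ge0}\ \sum_iw_i\rho_i\quad\text{subject to}\quad\sum_i(w_i-\hat w_i)\,\Pi_V\Phi(\theta_i)=0.$$
3. Normalize $w$ to have total mass one.

There are at most $k$ equality constraints, so $w$ has at most $k$ nonzero entries. We leave the total mass unconstrained, because fixing it would cost one more component.

**Theorem 3.2 (Distillation of an arbitrary teacher).** *Under Assumption 3, the student is a $k$-mixture within total variation distance $\varepsilon$ of $f_\nu$. It is computed in time $\mathrm{poly}(N,d,k,1/\varepsilon)$.*

Steps 1 and 2 adapt the kernel quadrature of Hayakawa, Oberhauser and Lyons (2022). Liu, Li and Moitra (2022) also prune mixtures by Carathéodory's theorem. The new point is that $k$ constraints suffice. Although the teacher's atoms need not be close to the true atoms, their features must, on average, lie close to a $k$-dimensional space.

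## 4 Teacher model construction and selection

It remains to find a teacher. Throughout this section, let
$$t=\min\{d,\ \lfloor2\log_2k\rfloor+1\}.$$

**Proposition 4.1 (An accurate teacher).** *Given $\delta\in(0,1/2)$ and samples from a $k$-mixture $f_\nu$, one can find in time $(dk/\delta)^{O(t)}$, with probability at least $0.96$, a finite mixture $f_{\hat\nu}$ with $\mathrm{TV}(f_{\hat\nu},f_\nu)\le\delta$.*

We follow the plan of Diakonikolas and Kane (2020): use moments to list candidate means, then fit weights by maximum likelihood. We construct the list differently. A sign-rank argument reduces their exponent $\log^2k$ to $\log k$. Distilling this teacher gives our main Gaussian result.

**Theorem 4.1 (Proper learning of Gaussian location mixtures).** *Mixtures of $k$ Gaussians $N(\theta_j,I_d)$ can be properly learned in time $\mathrm{poly}(d)\,(k/\varepsilon)^{O(t)}$.*

When the common covariance is unknown, we distill one teacher for each candidate covariance and select among the students on held-out data.

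**Corollary 4.1 (Unknown covariance).** *The same bound holds when the common covariance is $\sigma^2I_d$ with $\sigma$ unknown. For fixed $d$, mixtures with an arbitrary unknown common covariance $\Sigma\succ0$ can be properly learned in time $\mathrm{poly}(k,1/\varepsilon)$.*

## 5 Discussion

For the families studied here, an accurate overparameterized fit can be reduced to $k$ components in polynomial time. Three limitations remain. First, our methods do not cover component-specific variances. A wide Gaussian is itself a mixture of narrow ones, so an accurate teacher need not have the low-rank structure behind Theorem 3.2. Second, the Gaussian results use about as many samples as time steps, and we do not claim that the exponent $t$ is optimal. Finally, we have not optimized constants or tested the algorithms empirically.

## Appendix: Proofs and Derivations

### A.1 Proof of Proposition 3.1

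Let $\sigma=w^\circ-w^*$. If $\sigma=0$, we are done. Otherwise its last nonzero entry is positive, by minimality of $w^*$. Since $\sigma$ has at most $k$ positive entries, it has at most $2k-1$ sign changes, and so does $A\sigma$.

Label row $i$ with $+$ if $(Aw^*)_i=l_i$, and with $-$ if $(Aw^*)_i=u_i$. Each label equals the sign of $(A\sigma)_i$, because $w^\circ$ is strictly feasible. The labeled rows therefore form at most $2k$ maximal runs of equal labels.

Let $Z$ contain the last row of each run, omitting the final run if its label is $-$. Then $|Z|\le2k$. Every labeled row $i\notin Z$ has label $-(-1)^{z(i)}$, where $z(i)$ counts the elements of $Z$ greater than $i$.

Suppose the support of $w^*$ contains $k+1$ pairwise nonadjacent indices. Insert one index between each consecutive two. This gives $j_0<\dots<j_{2k}$ with $w^*$ positive at the even positions. Let $J$ consist of the last $|Z|+1$ of these indices. Define $e\in\mathbb R^N$, supported on $J$, by
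$$\langle x,e\rangle=-\det\begin{pmatrix}A_{Z,J}\\ x_J\end{pmatrix}\qquad\text{for all row vectors }x.$$

By total positivity, the entries of $e$ on $J$ alternate in sign and $e_{j_{2k}}<0$. Thus $e$ is negative only where $w^*$ is positive. Moreover, $(Ae)_i=0$ for $i\in Z$. For $i\notin Z$, sorting the rows of the determinant shows that $(Ae)_i$ has sign $-(-1)^{z(i)}$.

Hence $w^*+\eta e$ is feasible for small $\eta>0$, and it is lexicographically smaller than $w^*$. This is a contradiction. Covering the support greedily from the left therefore uses at most $k$ adjacent pairs. ∎

### A.2 Proof of Theorem 3.1

We first give a quantitative form of Whitney's (1952) theorem that TP matrices are dense among TN matrices.

**Lemma A.1.** *Let $A$ be an $n\times N$ TN matrix with entries in $[0,1]$, computable to $b$ bits in time $\mathrm{poly}(b)$. For $\tau\in(0,1)$, a rational TP matrix within $\tau$ of $A$ entrywise can be computed in time $\mathrm{poly}(n,N,1/\tau)$.*

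*Proof.* Let $m=\min(n,N)$ and $M=n+N+m$. Choose $q$ of order $\tau/M^2$ with $1/q$ an integer. Let $L$ and $R$ have entries $q^{(i-j)^2}$ and sizes $n\times(n+m)$ and $(N+m)\times N$. They are TP, being positive diagonal rescalings of the kernel $e^{2ij\log(1/q)}$. Their minors of order at most $m$ are positive integer multiples of $q^{mM^2}$.

The matrix $\mathrm{diag}(A,I_m)$ is TN and has a minor equal to one of every order up to $m$. By Cauchy–Binet, every minor of $L\,\mathrm{diag}(A,I_m)\,R$ is at least $q^{2mM^2}$. This product is within $O(qM^2)$ of $A$ entrywise. Rounding it to polynomially many bits keeps all minors positive. ∎

*The matrix $A$.* Consider any ordered intervals and ordered parameters. Integrating the determinant in Assumption 1 shows that the matrix of interval probabilities is TN. This remains true after tie-breaking. The matrix $A$ is obtained from the cell probabilities by multiplying by a block-diagonal matrix whose blocks are lower-triangular matrices of ones. That matrix is TN, so $A$ is TN.

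Each window probability is a difference of two convex combinations of values $F_\theta(x)$ and $F_\theta(x-)$. It therefore varies by at most $2\tau$ on each interval of the parameter grid.

*Feasibility.* Let $P$ be the target and $P_n$ the empirical distribution. We use the relative Vapnik–Chervonenkis inequality (Boucheron, Bousquet and Lugosi, 2005). With probability $0.99$, every interval $I$ satisfies
$$|P(I)-P_n(I)|\le C\Big(\sqrt{P_n(I)\log n/n}+\log n/n\Big).$$
Windows have empirical mass at most $1/k$, so their errors are at most $\tau$. Our choice of $n$ ensures $1/n\le\tau\le1/(5k)$.

Move each true atom to a neighboring grid point. This gives a $k$-sparse $w^\circ$ with $\|\tilde Aw^\circ-b\|_\infty\le4\tau$, so Proposition 3.1 applies. The lexicographic minimum is found by $N$ linear programs. Their optimal values are coordinates of vertices of one rational polytope, so they have polynomial bit length.

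*Accuracy.* The $k$ rows of $A$ for the full blocks sum to the all-ones row. The corresponding rows of $\tilde A$ sum to at least $1/2$ in every column. Hence $\|w\|_1\le2(1+5k\tau)\le4$.

Let $Q$ be the unnormalized mixture after merging. It follows that $|P-Q|$ is $O(\tau)$ on every window, and that both measures give mass $O(\tau)$ to every cell.

Up to parts of two cells, an interval is a signed sum of two windows and some full blocks. In a partition into intervals, each full block is used at most once. So for any partition into at most $2k$ intervals $J_i$,
$$\sum_i|P(J_i)-Q(J_i)|=O(k\tau).$$

Now take any finite partition into intervals. The vector of differences is a TN matrix applied to a vector with at most $2k$ nonzero entries. It has at most $2k-1$ sign changes, so merging runs of equal sign reduces to the previous case. Taking the supremum over partitions gives $\|P-Q\|_1=O(k\tau)=O(\sqrt{k\log n/n})$. Normalizing $Q$ at most doubles this error. ∎

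### A.3 Proof of Theorem 3.2

We need to pass between total variation and the kernel norm. Both directions use the following lemma.

**Lemma A.2.** *Let $I,J\subset(0,\infty)$ be nondegenerate compact intervals. There are $C>0$ and $c\in(0,1]$, depending on $I$ and $J$, such that every holomorphic $F$ with $|F|\le1$ on $\mathrm{Re}\,z>0$ satisfies*
$$\sup_J|F|\le C\Big(\int_I|F|^2\Big)^c.$$

*Proof.* By Cauchy's estimate, $F$ is Lipschitz on $I$ with a constant depending only on $I$. Hence $\sup_I|F|^3\le C\int_I|F|^2$. The two-constants theorem (Ransford, 1995) gives $|F(z)|\le(\sup_I|F|)^{\omega(z)}$, where $\omega$ is the harmonic measure of $I$ in the slit half-plane. Extended by one on $I$, the function $\omega$ is continuous and positive on $J$. ∎

**Lemma A.3.** *If $\mu=\sum_{j=1}^m\mu_j\delta_{\theta_j}$ and $\sum_j|\mu_j|\le1$, then $\|f_\mu\|_1\le Cm\|\mu\|_K^c$.*

*Proof.* Fix one atom and translate it to the origin. Put
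$$F_x(z)=\sum_j\mu_j\exp\{z(\langle x,\theta_j\rangle-|\theta_j|^2/2)\},$$
so that $f_\mu(x)=\varphi_0(x)F_x(1)$. For $x$ in the Voronoi cell of the origin, every $\langle x,\theta_j\rangle-|\theta_j|^2/2$ is nonpositive. Hence $|F_x|\le1$ on the right half-plane.

For $z\in I=[1/8,1/4]$, let $s=(z-z^2)/2\in[1/20,1/10]$. Then
$$\mathbb E F_g(z)^2=\sum_{i,j}\mu_i\mu_j\,e^{z^2\langle\theta_i,\theta_j\rangle-s|\theta_i|^2-s|\theta_j|^2}\le\sum_{i,j}\mu_i\mu_j\,e^{-s|\theta_i-\theta_j|^2}.$$
The inequality holds because $z^2\le2s$ and every power of $\langle\theta_i,\theta_j\rangle$ is a positive semidefinite kernel. Since $ds/dz\ge1/4$, we get $\mathbb E\int_IF_g^2\le C\|\mu\|_K^2$.

Lemma A.2 and Jensen's inequality bound the integral of $|f_\mu|$ over the cell by $C\|\mu\|_K^c$. Summing over the $m$ cells proves the claim. ∎

For the other direction, we first treat a localized target. The nested projections in Step 2 are borrowed from Liu and Li (2022).

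**Lemma A.4.** *For every $\lambda\ge1$ there are $B,C,c>0$, depending only on $\lambda$, with the following property. Let $\ell\ge1$ be an integer, and let $\pi,\hat\pi$ be measures of mass at most one. Suppose $\pi$ is supported on at most $m\ge1$ points, and*
$$m(d+1)\le e^\ell,\qquad\int e^{|u|^2/\lambda}d\pi\le e^{\lambda\ell},\qquad\|f_\pi-f_{\hat\pi}\|_1\le e^{-B\ell}.$$
*Then:*

*(a) $\hat\pi(|u|^2>B\ell)\le Ce^{-\ell}$;*

*(b) $\big|\int e^{-s|u|^2}d(\hat\pi-\pi)\big|\le Ce^{-c\ell}$ for all $s\in[1/10,2/5]$.*

*Proof.* Put $\delta=e^{-B\ell}$ with $B\ge4$. Let $D\ge1$ denote constants that depend on $\lambda$ but not on $B$. Set $v(u)=(1,u/\sqrt\ell)$ and $X=|v|^2\ge1$. Since $X^{2\ell}\le(2\lambda)^{2\ell}e^{|u|^2/\lambda}$, we have $\int X^{2\ell}d\pi\le D^\ell$.

*Step 1: Comparing polynomials.* Let $q(u)=\langle T,v(u)^{\otimes j}\rangle$ with $j\le2\ell$, and let $\|T\|$ be the Frobenius norm. Let $p$ be the polynomial with $\mathbb Ep(u+g)=q(u)$. Symmetrizing $T$ and using the Hermite expansion gives
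$$\mathbb Ep(u+g)^2=\sum_i\frac{\|\nabla^iq(u)\|^2}{i!}\le\|T\|^2\sum_i\binom ji\Big(\frac j\ell\Big)^iX^{j-i}\le\|T\|^2(3X)^{2\ell}.$$
Hence $\int p^2f_\pi\le D^\ell\|T\|^2$.

Let $\Omega=\{f_{\hat\pi}>2f_\pi\}$, so that $\int_\Omega f_{\hat\pi}\le2\delta$. Let $S=\{u:\Pr(u+g\in\Omega)\le81^{-\ell}/4\}$. Markov's inequality gives $\hat\pi(S^c)\le8\cdot81^\ell\delta$.

Gaussian hypercontractivity states that $(\mathbb Ep^4)^{1/2}\le3^{\deg p}\,\mathbb Ep^2$ (O'Donnell, 2014). By Cauchy–Schwarz, for $u\in S$, at most half of $\mathbb Ep(u+g)^2$ comes from $\Omega$. So the restriction $\pi'$ of $\hat\pi$ to any measurable $S'\subseteq S$ satisfies $\int p^2f_{\pi'}\le4\int p^2f_\pi$. Another application of Cauchy–Schwarz gives
$$\Big|\int q\,d(\pi'-\pi)\Big|=\Big|\int p\,(f_{\pi'}-f_\pi)\Big|\le D^\ell\|T\|\,\big(\delta+\hat\pi(S'^c)\big)^{1/2}.\tag{1}$$

*Step 2: Comparing radial moments.* Let $\Pi_0=1$. For $i\ge1$, let $\Pi_i$ project onto the span of $v(u)^{\otimes i}$ over the atoms $u$ of $\pi$. Then $Q_i=\Pi_{i-1}\otimes I-\Pi_i$ is a projection of rank at most $m(d+1)$. Define
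$$q_i=|Q_iv^{\otimes i}|^2,\qquad r_i=|\Pi_iv^{\otimes i}|^2,$$
and note that $r_i=Xr_{i-1}-q_i$. On the atoms of $\pi$, we have $q_i=0$ and $r_i=X^i$. For $i\le\ell$, both polynomials have the form in Step 1 with $\|T\|\le e^{\ell/2}$.

Applying (1) on $S$ gives $\int_S\sum_{i=1}^\ell q_i\,d\hat\pi\le D^\ell\delta^{1/2}$. Now take $S'=\{u\in S:\sum_{i=1}^\ell q_i\le\delta^{1/4}\}$, so that $\hat\pi(S'^c)\le D^\ell\delta^{1/4}$. On $S'$, the recursion yields $(1-\delta^{1/4})X^i\le r_i\le X^i$. Applying (1) to $r_i$, we obtain, for $0\le i\le\ell$,
$$\int X^id\pi'\le D^\ell,\qquad\Big|\int X^id(\pi'-\pi)\Big|\le D^\ell\delta^{1/8}.\tag{2}$$
For large $B$, part (a) follows from Markov's inequality.

*Step 3: Comparing Laplace transforms.* Let
$$F(z)=\int e^{-z|u|^2}d(\pi'-\pi)=e^{z\ell}\int e^{-z\ell X}d(\pi'-\pi).$$
It is bounded by $2$ on the right half-plane. For $0<z\le1$, expand $e^{-z\ell X}$ to order $\ell-1$. The remainder is at most $(z\ell X)^\ell/\ell!$, so (2) gives
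$$|F(z)|\le e^{2\ell}D^\ell\delta^{1/8}+2(e^2zD)^\ell.$$
Put $z_0=1/(e^3D)$. For large $B$, we have $|F|\le3e^{-\ell}$ on $[z_0/2,z_0]$. Lemma A.2 and the bound on $\hat\pi(S'^c)$ prove (b). ∎

To localize a general target, we use data fission (Leiner et al., 2025). If $x=\theta+g$, then $y=x+g'$ and $y'=x-g'$ are independent $N(\theta,2I)$ vectors given $\theta$.

**Lemma A.5.** *There are absolute $B,C,c>0$ with the following property. Suppose $\nu$ has at most $k$ atoms, $\ell$ is an integer with $e^\ell\ge k^2(d+1)$, and $\mathrm{TV}(f_\nu,f_{\hat\nu})\le e^{-B\ell}$. Then*
$$\Big|\int e^{-s|\theta-a|^2}d(\hat\nu-\nu)\Big|\le Ce^{-c\ell}\qquad\text{for all }a\in\mathbb R^d,\ s\in[1/20,1/5].$$

*Proof.* Take an event $E$ and a center $b$, both determined by $y$. Let $\pi$ and $\hat\pi$ be the laws of $(\theta-b)/\sqrt2$ restricted to $E$, when $\theta\sim\nu$ and $\theta\sim\hat\nu$ respectively. Then $f_\pi$ and $f_{\hat\pi}$ are the densities of $(y'-b)/\sqrt2$ restricted to $E$. By data processing, their $L^1$ distance is at most $2e^{-B\ell}$.

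Let $\zeta$ be the atom of $\nu$ nearest to $y$. Under $\nu$, an atom at distance $r$ from $\theta$ is chosen with probability at most $e^{-r^2/16}$. Hence $\mathbb E_\nu e^{|\theta-\zeta|^2/16}\le k$.

Apply Lemma A.4(a) with $b=\zeta$, the sure event, $m=k^2$ and $\lambda=8$. It gives an absolute $B_1\ge16$ such that, with $R^2=2B_1\ell$,
$$\Pr(|\theta-\zeta|>R)\le Ce^{-\ell}$$
under $\hat\nu$. The same holds under $\nu$ by Markov's inequality.

Next take $b=a$ and $E=\{|\zeta-a|\le2R\}$. On $E$, we have $|\theta-a|^2/2\le|\theta-\zeta|^2+4R^2$. So $\int e^{|u|^2/16}d\pi\le ke^{R^2/4}$, and Lemma A.4(b) applies with $\lambda=16+B_1$. This bounds the contribution of $E$.

Outside $E$, either $|\theta-\zeta|>R$, or the integrand is at most $e^{-R^2/20}$. ∎

We can now prove the theorem. Take $\ell=\lceil C_1\log(kd/\varepsilon)\rceil$ with $C_1$ large, and then take $C_0$ large enough for Lemma A.5 to apply. Let $\eta=Ce^{-c\ell}$ be its bound.

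Let $M=\int\Phi\otimes\Phi\,d\nu$, and define $\hat M$ in the same way from $\hat\nu$. Both $K$ and $K^2$ are averages of the kernels in Lemma A.5. Therefore
$$\|\hat\nu-\nu\|_K^2\le2\eta,\qquad\|\hat M-M\|_{\mathrm{HS}}^2=\iint K^2\,d(\hat\nu-\nu)\,d(\hat\nu-\nu)\le2\eta.$$

Let $\Pi_*$ project onto the range of $M$, which has dimension at most $k$. Both operators have trace one. By optimality of $V$,
$$\sum_i\hat w_i\rho_i^2\le1-\mathrm{tr}(\Pi_*\hat M)=\mathrm{tr}\big(\Pi_*(M-\hat M)\big)\le\sqrt{2k\eta}.$$

Identify $w$ with the measure $\sum_iw_i\delta_{\theta_i}$. The vector $\hat w$ is feasible for the linear program, so
$$\|w-\hat\nu\|_K\le\sum_i(w_i+\hat w_i)\rho_i\le2(2k\eta)^{1/4}.$$
Thus $\|w-\nu\|_K\le\eta'$, where $\eta'=\sqrt{2\eta}+2(2k\eta)^{1/4}\le1$.

Since $K\ge0$ and $w$ is $k$-sparse, $\|w\|_1^2\le k\|w\|_2^2\le k\|w\|_K^2\le4k$. Applying Lemma A.3 to $(w-\nu)/(3\sqrt k)$ gives $\|f_w-f_\nu\|_1\le Ck^{3/2}\eta'^{\,c}$. This is at most $\varepsilon$ for large $C_1$. Normalizing at most doubles the $L^1$ error, so the total variation error is at most $\varepsilon$. ∎

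### A.4 Proof of Proposition 4.1

Fix $\beta\in(0,1/4)$, and call an atom *heavy* if its weight is at least $\beta/k$. Let $\psi(u)=(\prod_{i\in S}u_i)_{|S|\le t}$ be the vector of multilinear monomials of degree at most $t$. The next lemma holds for any $1\le t\le d$.

**Lemma A.6.** *For $\tau\in(0,1)$, in time $\mathrm{poly}((2d)^t,k,1/\beta,1/\tau)$ one can compute $m=\lceil2(k/\beta)\log(100k)\rceil$ pairs $(a,W_a)$, with $a\in\mathbb R^d$ and $W_a$ a subspace of dimension at most $k$. With probability $0.98$, every heavy atom $\theta$ has a pair with*
$$|\theta-a|\le2\sqrt d,\qquad\mathrm{dist}(\psi(\theta-a),W_a)\le\tau.$$

*Proof.* Let the points $a$ be $m$ samples. Since $\Pr(|g|\le2\sqrt d)\ge3/4$, each heavy atom has such a point within $2\sqrt d$, with overall probability $0.99$.

Split fresh samples into $(y,y')$ as above, and define
$$M_a=\mathbb E\big[\mathbf 1\{|y-a|\le5\sqrt d\}\,\psi(\theta-a)\psi(\theta-a)^\top\big].$$
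This matrix has rank at most $k$. A heavy atom within $2\sqrt d$ of $a$ enters it with weight at least $\beta/(2k)$.

Each entry involves a monomial with exponents $\alpha_i\le2$ and total degree at most $2t$. It has the unbiased estimator
$$\mathbf 1\{|y-a|\le5\sqrt d\}\prod_iH_{\alpha_i}(y_i'-a_i),$$
where $H_0=1$, $H_1(x)=x$ and $H_2(x)=x^2-2$. Given $\theta$, the product has second moment at most $(C(1+|\theta-a|^2))^{2t}$. When the indicator is one, $|\theta-a|\le5\sqrt d+|y-\theta|$. So the estimator has second moment at most $(Cd)^{2t}$.

By Chebyshev's inequality, within the stated budget we estimate all $M_a$ to operator norm $\gamma=\beta\tau^2/(4k)$ with probability $0.99$. Let $W_a$ be the top $k$-dimensional eigenspace of the estimate. Every unit vector $x\perp W_a$ has $x^\top M_ax\le2\gamma$, which gives the claim. ∎

*Listing candidate means.* Put $h=\beta/\sqrt d$, and draw $\xi$ uniformly from $[0,h]$. Call the points of $\xi+h\mathbb Z$ in $[-2\sqrt d,2\sqrt d]$ *thresholds*. There are at most $G=4d/\beta+1$ of them, and they cut this range into intervals of length at most $h$.

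Let $\kappa=h/(200kdm)$. With probability $0.99$, no coordinate of any $\theta-a$, with $\theta$ an atom, is within $\kappa$ of a threshold. Use Lemma A.6 with $\tau=\frac12(\kappa/(1+2\sqrt d))^t$.

Fix $a$. View each $L\in W_a$ as a linear functional on multilinear polynomials of degree at most $t$, acting on their coefficient vectors. Say that a sequence of intervals $(I_1,\dots,I_j)$ *passes* if some $L\in W_a$ satisfies
$$\prod_{i\in S}\mathrm{sgn}(I_i-b_i)\cdot L\Big(\prod_{i\in S}(u_i-b_i)\Big)\ge1\tag{3}$$
for all $S\subseteq\{1,\dots,j\}$ with $|S|\le t$ and all thresholds $b_i$. Here $\mathrm{sgn}(I_i-b_i)$ records on which side of $b_i$ the interval lies. This test is a linear program with at most $(dG+1)^t$ constraints. Prefixes of passing sequences also pass.

Let $\theta$ be a heavy atom served by $a$, and let $L_0$ be the projection of $\psi(\theta-a)$ onto $W_a$. Each polynomial in (3) has absolute value at least $\kappa^t$ at $\theta-a$. The functional $L_0$ reproduces that value to within $\tau(1+2\sqrt d)^t=\kappa^t/2$. So the intervals containing the coordinates of $\theta-a$ pass, with $L=2\kappa^{-t}L_0$.

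We claim that at most $(dG+1)^t$ sequences of each length pass. This is immediate if $t=d$. Otherwise $2^{t/2}>k$. Encode a sequence by the signs $\mathrm{sgn}(I_i-b)$, indexed by at most $dG$ pairs $(i,b)$.

Suppose the passing sequences shatter $t$ pairs. These must involve distinct coordinates, since thresholds on one coordinate are nested. Take one functional $L$ for each of the $2^t$ sign patterns. Evaluate it on the $2^t$ polynomials in (3) formed from subsets of these pairs.

The resulting matrix has rank at most $k$, and by (3) it has the sign pattern of a Hadamard matrix. Forster (2002) proved that every real matrix with the sign pattern of a $2^t\times2^t$ Hadamard matrix has rank at least $2^{t/2}$. This is a contradiction. The Sauer–Shelah lemma now proves the claim.

We can therefore enumerate the passing sequences one coordinate at a time. List the centers of the passing boxes of full length, translated by $a$, over all $a$. The list has $N=(dk/\beta)^{O(t)}$ points and contains a point within $\beta$ of each heavy atom.

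The other atoms have total weight at most $\beta$, and $\mathrm{TV}(\varphi_\theta,\varphi_{\theta'})\le|\theta-\theta'|$. Hence some mixture $f^*$ on the list is within $\alpha=2\beta$ of $f=f_\nu$.

*Fitting the weights.* Let $\Delta$ be the set of probability vectors on the list with all entries at least $\alpha/N$. On $\Delta$, the ratios $\varphi_{\theta_i}/f_w$ are bounded by $N/\alpha$ and are $(N/\alpha)^2$-Lipschitz in $w$ for the $\ell_1$ norm. A net argument and Hoeffding's inequality show that $\mathrm{poly}(N/\alpha)$ fresh samples estimate all their expectations to within $\alpha$, with probability $0.99$.

The empirical log-likelihood is concave on $\Delta$, with second derivatives bounded by $(N/\alpha)^2$. So the Frank–Wolfe method reaches duality gap $\alpha$ in polynomial time (Jaggi, 2013). That is, it finds $w\in\Delta$ such that the empirical mean of $f_{w'}/f_w$ is at most $1+\alpha$ for every $w'\in\Delta$.

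Choose $w'$ with $f_{w'}\ge(1-\alpha)f^*$. Then
$$\int\frac{ff^*}{f_w}\le\frac{1+2\alpha}{1-\alpha}\le1+6\alpha.$$
Let $f_-=\min(f,f^*)$, which has mass at least $1-\alpha$. We obtain
$$\|f_--f_w\|_1^2\le\int\frac{(f_--f_w)^2}{f_w}\le(1+6\alpha)-2(1-\alpha)+1=8\alpha.$$
Thus $\mathrm{TV}(f,f_w)\le2\sqrt\alpha$. Taking $\beta=\delta^2/8$ finishes the proof. ∎

### A.5 Proof of Theorem 4.1

We first reduce the dimension. Apply Lemma A.6 with degree one and $\beta=\tau=\varepsilon/8$. Let $U$ be spanned by all the points $a$ and the projections of the spaces $W_a$ onto their last $d$ coordinates. Then $\dim U\le\min\{d,\mathrm{poly}(k/\varepsilon)\}$, and every heavy atom is within $\varepsilon/8$ of $U$. Projecting all the means onto $U$ therefore changes the mixture by at most $\varepsilon/4$.

Fresh samples projected onto $U$ come exactly from the projected $k$-mixture on $U$. Apply Proposition 4.1 and Theorem 3.2 there, with target error $\varepsilon/2$. This takes time $(k/\varepsilon)^{O(t)}$, in addition to the projections.

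Regard the resulting means as points of $\mathbb R^d$. This multiplies both densities by the same Gaussian density on $U^\perp$, so it preserves their distance. The total failure probability is at most $0.06$. ∎

### A.6 Proof of Corollary 4.1

Let $n\ge1/\varepsilon$ bound the sample size in Theorem 4.1, and first fix $d$. Among $kd+1$ samples, some $d+1$ come from the same component. Condition on the labels and fix such a tuple.

Its differences from its first member form a matrix $Y=\Sigma^{1/2}\Gamma$. Here $\Gamma$ is almost surely invertible, and its law depends only on $d$. Thus $\Sigma=YHY^\top$ with $H=(\Gamma^\top\Gamma)^{-1}$. With probability $0.99$, the eigenvalues of $H$ lie in $[1/C_d,C_d]$ for a constant $C_d$.

Enumerate all tuples, and all $H$ in a grid of mesh $c_d/n$ on this range. This gives a list of polynomial size containing some $\Sigma'$ with
$$\mathrm{TV}(N(0,\Sigma),N(0,\Sigma'))\le1/(100n).$$
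For this candidate, the law of $n$ fresh samples is within $0.01$ of the law of $n$ samples from a $k$-mixture with covariance $\Sigma'$.

For every candidate, whiten the data and run the learner of Theorem 4.1, stopping it at its time bound. With probability at least $0.92$, one of the outputs has error $O(\varepsilon)$.

The Scheffé tournament selects, from $M$ densities that can be evaluated and sampled, one whose error is at most a constant times the best error plus $O(\varepsilon)$. It uses $O(\varepsilon^{-2}\log(2M))$ samples and polynomial time, and succeeds with probability $0.99$ (Devroye and Lugosi, 2001). Rescaling $\varepsilon$ proves the claim for fixed $d$.

For $\Sigma=\sigma^2I_d$, use pairs among $k+1$ samples instead. With probability $0.99$, the distance between two samples from one component determines $\sigma$ within a factor $O(\sqrt d)$. A geometric grid with ratio $1+c/(n\sqrt d)$ then plays the same role. ∎
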